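\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Hambar}{\overline{\mathrm{Ham}}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\np}{\mathbf{n}}
\newcommand{\so}{\mathbf{s}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}

\title[Non-simplicity in dimension four]{An energy-capacity-type inequality and non-simplicity of groups of Hamiltonian homeomorphisms in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the group of Hamiltonian homeomorphisms of the monotone $S^2\times S^2$ is not simple, and that every closed symplectic four-manifold has a two-point blow-up with the same property. In these groups, a generic element is not a product of elements with small support. The proof rests on an energy-capacity-type inequality for symplectic embeddings which are prescribed only outside a thin tube.
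\end{abstract}

\maketitle

\section{Introduction and results}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold. Hamiltonian vector fields are defined by $dH=\omega(X_H,\cdot)$, their flows are written $\phi_H^t$, and $\Ham(M,\omega)$ is the group of Hamiltonian diffeomorphisms. A \emph{Hamiltonian homeomorphism} is a homeomorphism which is a uniform limit of Hamiltonian diffeomorphisms. With the $C^0$--topology, these maps form a Polish group $\Hambar(M,\omega)$.

By a theorem of Banyaga \cite{banyaga}, $\Ham(M,\omega)$ is simple. Whether the same holds for $\Hambar(M,\omega)$ is one of the basic problems of $C^0$--symplectic topology. It goes back to Fathi \cite{fathi}, who proved that the corresponding group of volume-preserving homeomorphisms is simple in dimension at least three, and it was a motivation for the work of Oh and M\"uller \cite{oh-muller}. For surfaces it has been solved, following the case of the disc \cite{CGHS}.

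\begin{theo}[Cristofaro-Gardiner--Humili\`ere--Mak--Seyfaddini--Smith \cite{CGHMSS}]\label{theo surfaces}
If $M$ is a closed surface, then $\Hambar(M,\omega)$ is not simple.
\end{theo}

The proofs use infinite sequences of spectral invariants which recover the Calabi invariant in the limit. They come from periodic Floer homology or from Lagrangian links (see also \cite{PS}), and are specific to surfaces. As far as we know, the question has not been decided for any closed manifold of higher dimension. Our main theorem decides it for a large class of four-manifolds.

Given a compact set $K\subsetneq M$, let $N_K$ be the subgroup generated by all $h\in\Hambar(M,\omega)$ whose support is disjoint from $\gamma(K)$ for some $\gamma\in\Ham(M,\omega)$. It contains every element whose support has sufficiently small diameter. It is also normal: if $x_k\in \Ham(M,\omega)$ converges to $x$, then $x_k\gamma(K)$ misses the support of $xhx^{-1}$ for large $k$.

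\begin{theo}\label{theo main}
Suppose that $\dim M=4$ and that $M$ contains a closed embedded symplectic surface $T$ and two immersed symplectic spheres $F_0$, $F_1$ such that
\begin{itemize}
\item[(i)] $F_0$ and $F_1$ have trivial normal bundles and the same area,
\item[(ii)] $F_1$ is disjoint from $T$, while $F_0$ meets $T$ exactly once, and does so $\omega$--orthogonally.
\end{itemize}
Let $K$ be the union of $F_0$, $F_1$ and, if they are disjoint, a smooth arc joining them. Then $N_K$ is meagre in $\Hambar(M,\omega)$. In particular, $\Hambar(M,\omega)$ is not simple.
\end{theo}

\subsection*{Applications}
The hypotheses of Theorem \ref{theo main} are easy to meet, and they impose no restriction on the fundamental group.

\begin{theo}\label{theo examples}
The group $\Hambar(M,\omega)$ is not simple when $M$ is the product of two spheres of equal area. Moreover, every closed connected symplectic four-manifold has two-point blow-ups, with equal and arbitrarily small weights, for which this group is not simple.
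\end{theo}

Hamiltonian diffeomorphisms can be fragmented into pieces with small support \cite{banyaga}. So can Hamiltonian homeomorphisms of surfaces \cite{fathi}, and quantitative versions of this fact are an important tool in dimension two \cite{leroux, EPP}. In dimension four, fragmentation fails.

\begin{corol}\label{corol fragmentation}
A generic Hamiltonian homeomorphism of the product of two spheres of equal area is not a finite product of Hamiltonian homeomorphisms supported in symplectically embedded balls.
\end{corol}

\subsection*{The inequality behind the main theorem}
We use a localization trick from the work of Humili\`ere, Leclercq and Seyfaddini \cite{HLS}. Their energy-capacity-type inequality applies to a Hamiltonian which is known on an open set and arbitrary elsewhere. To use it on a $C^0$--small map, they take a commutator with a fixed smooth map, as in \cite{BS}. This localizes the support, and the result can be transplanted to a closed rational manifold, where the inequality is available. We also localize by commutators, and then apply an inequality which detects the Calabi invariant.

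Let $S^2$ be the round sphere with area form $\sigma$ of total area $1$ and poles $\np$, $\so$. We give $S^2\times\R^2$ the coordinates $(z,a,\theta)$, the product metric and the form $\sigma+da\wedge d\theta$. We fix $\eta=1/100$.

\begin{definition}\label{def cutoff}
Let $\tau\in\Ham(S^2,\sigma)$, let $D\subset S^2$ be a closed round disc and let $\eps>0$. A \emph{$(D,\eps)$--cut-off} of $\tau$ is a smooth symplectic embedding
$$\Xi: S^2\times\R\times[0,1]\to S^2\times\R^2$$
with the following properties:
\begin{enumerate}
\item $\Xi$ commutes with a translation $a\mapsto a+\ell$, $\ell>0$, and moves every point by less than $\eta$,
\item $\Xi=\Id$ for $\theta\leq\frac14$,
\item $\Xi=e\circ(\tau\times\Id)$ for $\theta\geq\frac34$, where $e$ moves every point by less than $\eps$, and fixes $(z,a,\theta)$ unless $z$ lies in the disc concentric to $D$ of half the radius.
\end{enumerate}
\end{definition}

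\begin{theo}\label{theo base}
Let $H\geq 0$ be a smooth function on $S^2$ supported within distance $\frac1{10}$ of $\so$. There exist a disc $D$ disjoint from $\supp (H)$ and $\eps>0$ such that, if $\phi_H^1$ has a $(D,\eps)$--cut-off, then
$$\int_{S^2}H\,\sigma\leq 32 .$$
\end{theo}

Nothing is assumed about the derivatives of $e$. For instance, $e$ could be a thin twist whose Calabi invariant cancels that of $\phi_H^1$.

We prove Theorem \ref{theo base} in Section \ref{section base}, Theorem \ref{theo main} in Section \ref{section main}, and the applications in Section \ref{section applications}. Several other ideas are borrowed. Small twists with large Calabi invariant, and the link between simplicity and fragmentation, come from \cite{fathi, oh-muller, leroux}. Detecting the Calabi invariant by curves passing through a ball packing of the region under a graph is the approach of Edtmair and Hutchings \cite{EH}; see also \cite{hutchings, edtmair}. Making a small support invisible by composing with a map that displaces it is the mechanism of the $C^0$--estimates in \cite{seyfaddini, CGHS}. Pulling back $C^0$--small maps by immersions comes from Kirby's torus trick \cite{kirby}.

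\subsection*{Scope of the method}
We use holomorphic curves in dimension four, and two distinct homology classes with the same area and the same Chern number. We obtain nothing for $\C P^2$, for the ball, or in dimension six and above.

\section{A review of holomorphic curves in dimension four}

Almost complex structures are always compatible with the symplectic form. A $J$--curve is a finite union of simple $J$--holomorphic curves with positive integer multiplicities. Besides positivity of intersections, we need the following facts.

\begin{prop}\label{prop facts}\
\begin{enumerate}
\item (Ruling, \cite{mcduff90}) For every $J$ on $S^2\times T^2$ with a product form, the $J$--spheres in the class of $S^2\times\{\mathrm{pt}\}$ are the fibres of a smooth fibration.
\item (Recognition, \cite{mcduff90, LM}) Let $X$ be a closed simply connected symplectic four-manifold. Suppose $H_2(X;\Z)$ has a basis $B,F$ with $B^2=F^2=0$ and $B\cdot F=1$, where $F$ is the class of an embedded symplectic sphere. Then $X$ is symplectomorphic to a product of two spheres, of classes $B$ and $F$.
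\item (Existence, \cite{taubes, LL, mcduff98}) On such a product, for every $J$ and $d\geq1$, any $d^2+2d$ points lie on a $J$--curve of class $d(B+F)$.
\item (Monotonicity, \cite{gromov}) If $J$ is standard on a symplectic ball of capacity $c$, a closed $J$--curve through its centre has area at least $c$ in the ball. For any $J$ on a closed manifold there is $c_0>0$ such that, in any covering space, a proper $J$--holomorphic curve in a ball of radius $1$ which passes through its centre has area at least $c_0$.
\item (Liouville class, \cite{sikorav}) Let $O\subset\R^2$ be open. If a Lagrangian embedding $T^2\to T^2\times O\subset T^*T^2$ induces the identity on $H_1$, then its Liouville class belongs to $O$.
\end{enumerate}
\end{prop}

\section{Proof of the energy-capacity-type inequality}\label{section base}

This section proves Theorem \ref{theo base}. We assume that $\int H\sigma>32$, choose $D$ and $\eps$, and derive a contradiction from the existence of a cut-off $\Xi$.

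\subsection*{The constants}
Put $Y=S^2\times\R\times\R/\Z$. Fix a smooth $b:\R\to\R$ with $b(\theta+1)=b(\theta)+1$, $0\leq b'\leq 3$, and $b=0$ on $[-\frac14,\frac14]$. The open set
$$\mathcal S=\{0<a<b'(\theta)H(z)\}\subset Y$$
has volume $\int H\sigma$. A ball fills the fraction $\pi^2/32>\frac14$ of a four-dimensional cube. Hence $\mathcal S$ contains $k$ disjoint closed symplectic balls of a common capacity $c$, whose total volume $kc^2/2$ exceeds $8$. Thus
\begin{equation}\label{eq packing}
kc>4\sqrt k .
\end{equation}
Let $d=\lfloor\sqrt k\rfloor$, so that $k\leq d^2+2d$. Choose an integer $p>\max(d,300)$ such that the balls lie in $\{a>3/p\}$.

Let $R=\phi_\rho^1$ be the rotation by $2\pi/p$ in the positive direction about $\np$. Here $\rho$ is an affine function of the height, with $\rho(\np)=0$ and $|\rho|\leq 1/p$. We use a second system of coordinates $(w,u,\theta)$ on $Y$:
$$w=\phi_\rho^{-b(\theta)}(z),\qquad u=a-b'(\theta)\rho(z).$$
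In these coordinates the symplectic form is $w^*\sigma+du\wedge d\theta$. The function $u$ is well defined on $Y$, whereas $w$ changes to $R^{-1}w$ when $\theta$ increases by $1$. We obtain a map $q=[w]:Y\to S^2/R$, and a complex structure $J_0$ on $Y$ for which $w$ and $u+i\theta$ are holomorphic. The balls lie in $\{u>0\}$.

Choose concentric closed discs $D\subsetneq D^+$ in the open southern hemisphere, away from $\so$ and $\supp(H)$, such that the $p$ rotates of $D^+$ are disjoint. Choose small closed round discs about the two poles, disjoint from these rotates; we call them the \emph{polar discs}. Take $s>0$ so small that, for paths in $S^2$ of length less than $s$,
\begin{itemize}
\item a path starting in $D$ stays in the interior of $D^+$,
\item a path from a point $w$ to $R^jw$, $0<|j|<p$, lies in the interior of a polar disc.
\end{itemize}
Finally, take $\eps$ smaller than $\eta$ and than half the radius of $D$, with
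\begin{equation}\label{eq epsilon}
4d\eps\leq \frac{s^2}{d+1}.
\end{equation}
From now on, $\Xi$ is a $(D,\eps)$--cut-off of $\phi_H^1$.

\subsection*{Transplanting to a closed rational manifold}
The time-one map of the Hamiltonian $-b(\theta)H(z)$ is
$$\Theta(z,a,\theta)=\big(\phi_H^{-b(\theta)}(z),\,a-b'(\theta)H(z),\,\theta\big).$$
The embedding $\Xi\circ\Theta$ of $S^2\times\R\times[0,1]$ is the identity for $\theta\leq \frac14$ and equals $e$ for $\theta\geq\frac34$. It sends $\{0\leq\theta\leq1-\eps\}$ into $\{0\leq\theta<1\}$, because it does so on the boundary. It therefore descends to an $\ell$--periodic symplectic embedding
$$f:Y\setminus W\to Y,\qquad W=D\times\R\times[-\eps,\eps].$$
The complement $W'$ of its image lies in $D\times\R\times[-2\eps,\eps]$. Note that $f(\mathcal S)\subset\{a<\eta\}$.

Define $h:Y\to\R$ by $h=u\circ f^{-1}$ outside $W'$ and $h=a$ on $W'$. This function is continuous except for jumps of size at most $\eps$ along $\partial W'$, and it satisfies $a\leq h+2\eta$.

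Let $X_\infty\cong S^2\times\C$ be the symplectic manifold obtained from $\{a\leq1\}\subset Y$ by collapsing the $\theta$--circles in $\{a=1\}$. It contains the images of the $k$ balls. We write $F$ for the class of the first factor. For $z$ in the open northern hemisphere $U$, put
$$\Sigma_z=f(\{z\}\times\R\times\R/\Z).$$
Over $U$ we have $f=\Xi$, so $\Sigma_z$ is $\eta$--close to the standard cylinder. Close up the half $f(\{z\}\times(-\infty,0]\times\R/\Z)$ by a singular disc $\Delta_z\subset\{a\geq-1\}\subset X_\infty$ lying within distance $\eta$ of $\{z\}\times\C$.

The next lemma says that $\Xi$ has nearly the same action on two open sets where it is the identity. It is the counterpart of the inequality for two open sets in \cite{HLS}.

\begin{lemma}\label{lemma action}
We have $\omega(\Delta_\np)\leq 2$.
\end{lemma}
\begin{proof}
Let $(x,y)$ be action-angle coordinates on $U\setminus\{\np\}$, with $x=0$ at $\np$. Let $\delta$ be the circle at distance $\frac15$ from $\np$. The Lagrangian torus $f(\delta\times\{0\}\times\R/\Z)$ lies in $(U\setminus\{\np\})\times(-\eta,\eta)\times\R/\Z$ and is homotopic there to the standard one. By Proposition \ref{prop facts}(5), the integral of $x\,dy+a\,d\theta$ over its $\theta$--circles belongs to $(-\eta,\eta)$. The same is true for the circle $f(\{\np\}\times\{0\}\times\R/\Z)$, which is joined to them by a Lagrangian annulus. The primitive $x\,dy+(a-1)\,d\theta$ of $\omega$ is smooth on $U\times\C$, so Stokes' formula gives $|\omega(\Delta_\np)-1|<\eta$.
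\end{proof}

Extend $f_*J_0$ to an $\ell$--periodic almost complex structure $J_1$ on $Y$. We have no control over $J_1$ on $W'$. For $w_0\neq\np$ near $\np$, consider the $J_1$--holomorphic cylinder $\Gamma=f(q^{-1}([w_0]))$. It winds $p$ times in the $\theta$--direction and once, positively, around $\Sigma_\np$.

\begin{lemma}\label{lemma cap}
For $w_0$ close enough to $\np$, the end $a\to-\infty$ of $Y$ can be replaced by a compact symplectic cap, diffeomorphic to $S^2\times D^2$, in such a way that:
\begin{enumerate}
\item the cylinders $\Sigma_z$, for $z$ near $\np$, extend to pairwise disjoint planes,
\item $\Gamma$ extends to an embedded symplectic plane, whose intersection number is $1$ with the extension of $\Sigma_\np$ and $p$ with the spheres of the cap.
\end{enumerate}
Removing the central sphere of the cap gives back the manifold $Y$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop facts}(1) to $Y/\ell\Z$. The cylinder $\Sigma_\np$ is $J_1$--holomorphic, so it meets each fibre once, transversally. We obtain a periodic fibration $\pi:Y\to\Sigma_\np\cong\R\times\R/\Z$ by $J_1$--spheres. For $z$ in a small closed disc $U_0$ about $\np$, the cylinder $\Sigma_z$ is $C^1$--close to $\Sigma_\np$ and is therefore a section. Likewise $\Gamma$ is positively transverse to the fibres, if $w_0\in U_0$ is close enough to $\np$.

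Trivialize $\pi$ over a closed annulus so that $\Sigma_z$ becomes the constant section $z$, for all $z\in U_0$. This is possible because the diffeomorphisms of $S^2$ fixing $U_0$ form a connected group. Use the coordinate $\zeta=e^{2\pi(a+i\theta)}$ on the base, and fill in the annulus to a disc, with the trivial bundle over it. The sections $\Sigma_z$ extend as constants.

In this trivialization $\Gamma$ is the graph of a $p$--valued function $z=r_0e^{i\vartheta(a,\theta)}$, with $\vartheta(a,\theta+p)=\vartheta(a,\theta)+2\pi$. Such a graph is embedded exactly when $0<\vartheta(a,\theta+j)-\vartheta(a,\theta)<2\pi$ for $0<j<p$, which is a convex condition. Moving inward, we can thus interpolate to $\vartheta=2\pi\theta/p$, and then change the radius so that $\Gamma$ becomes $\{z^p=\zeta\}$ near $\zeta=0$. This extension is embedded and has the stated intersection numbers. It is positively transverse to the fibres except at one point, where it is positively tangent to a fibre.

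We finish with Thurston's construction \cite{thurston}. Over the annulus write $\omega=\sigma+d\mu$. Let $\beta$ be a function on the base, with values in $[0,1]$, equal to $1$ near the outer edge and to $0$ from the inner edge on. The closed form $\sigma+d(\beta\mu)$ is positive on every fibre. Let $\nu\geq0$ be a $2$--form on the disc which vanishes near the outer edge, and is positive on the closure of the set where $\beta\neq1$ or $\Gamma$ was modified. For large $A$, the form $\sigma+d(\beta\mu)+A\pi^*\nu$ is symplectic and positive on $\Gamma$, and it equals $\omega$ near the outer edge.
\end{proof}

Fix $w_0$ and such a cap. By periodicity, we may assume that it replaces a subset of $\{h<-1\}$. For a large $\Lambda\in\ell\Z$, translate the cap by $-\Lambda$ and attach it to $X_\infty$. This gives a closed symplectic manifold $X_\Lambda$. Let $B$ be the sphere formed by $\Delta_\np$, the left half of $\Sigma_\np$ and its extension. Below, $O(\cdot)$ and $o(\cdot)$ refer to $\Lambda\to\infty$, with all other data fixed. We have
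$$\omega(F)=1,\qquad\omega(B)=\Lambda+O(1),\qquad B\cdot F=1 .$$

We claim that $B^2=0$. The same construction with $z$ near $\np$ gives a push-off of $B$, which meets $B$ only in $\{a\geq-2\}$. The intersection number in that region is unchanged as $z$ moves in $U\setminus\{\np\}$. It vanishes when $z$ is at distance more than $2\eta$ from $\np$, which proves the claim.

Since $X_\Lambda$ is the union of $S^2\times\C$ and a sphere, it is simply connected with Euler characteristic $4$. So Proposition \ref{prop facts}(2) applies. Choose $J$ on $X_\Lambda$ which equals $J_1$ on $\{-\Lambda\leq h\leq0\}$, is standard on the $k$ balls, and makes $\Gamma$ holomorphic everywhere to the left of $\{h=0\}$. By Proposition \ref{prop facts}(3), there is a $J$--curve $C$ of class $d(B+F)$ through the centres of the balls. Its area is
\begin{equation}\label{eq total}
\omega(C)=d\,\omega(B)+d=d\Lambda+O(1).
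\end{equation}

\subsection*{The curve does not see the tube}
The point of the rotation $R$ is that a cylinder $q=\mathrm{const}$ passing through $W$ closes up only after $p>d$ turns. Put $C^0=f^{-1}(C)\cap\{-\Lambda\leq u\leq0\}$. This is a $J_0$--holomorphic curve in the complement of $W$.

\begin{lemma}\label{lemma neck}
For every $t\in[0,\Lambda]$, the area of $C^0\cap\{u\geq-t\}$ is at least $dt$. Moreover, for large $\Lambda$ there is $t\in[4,\Lambda-4]$ such that:
\begin{enumerate}
\item $C$ is disjoint from a neighbourhood of $W'\cap\{|a+t|\leq1\}$,
\item $C^0$ is transverse to $\{u=-t\}$ and meets it in loops of total $\theta$--degree $d$. Their $w$--components have total length $o(1)$ and lie at distance $o(1)$ from the poles.
\end{enumerate}
\end{lemma}
\begin{proof}
For all but countably many $v$, the slice $C_v=C^0\cap\{u=v\}$ is a $1$--manifold on which $\theta$ is a local coordinate. We only consider such levels. Counting multiplicities, set
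$$m(v)=\int_{C_v}d\theta,\qquad E(v)=\int_{C_v}\Big|\frac{\partial w}{\partial\theta}\Big|^2d\theta .$$
Over any interval of levels, the integral of $du\wedge d\theta$ on $C^0$ equals $\int m\,dv$, and the integral of $w^*\sigma$ is at least $\int E\,dv$.

For $\eps<\theta<1-\eps$, the spheres $\{u+i\theta=\mathrm{const}\}$ avoid $W$ and are mapped by $f$ to $J$--spheres of class $F$. Hence $C^0$ has degree $d$ over this part of the base, and $m\geq d(1-2\eps)$.

\medskip\noindent\textbf{Good levels.}
Call $v$ \emph{good} if $m(v)\leq d+1$ and $E(v)<s^2/(d+1)$. By the Cauchy--Schwarz inequality, the $w$--length of a good slice is less than $s$. Each of its components is a loop, or an open arc whose two ends converge to points of $W$.

Consider such an arc. It lifts to a path on which $\theta$ increases. This path starts with $|\theta|\leq\eps$ and $w\in D$, and ends with $|\theta-j|\leq\eps$ and $w\in R^{-j}D$, for some integer $j$. We have $0\leq j\leq d<p$, since the slice crosses $\{\theta=\frac12\}$ exactly $d$ times. The choice of $s$ now forces $j=0$. So the arcs lie in the region where $z\in D^+$ and $|\theta|\leq\eps$, and the loops have total degree $d$. By the choice of $s$ again, the loops lie over the polar discs. In particular, $m(v)\geq d$ at good levels.

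At any other level, either $m>d+1$, or $E\geq4d\eps$ by \eqref{eq epsilon}. Therefore
\begin{equation}\label{eq density}
m+\tfrac12E\geq d\quad\text{almost everywhere.}
\end{equation}
This proves the first assertion. Write $\mathcal E=\int_{C^0}w^*\sigma$. From \eqref{eq total} we get
$$\int_{-\Lambda}^0\big(m+\tfrac12E-d\big)\,dv+\tfrac12\mathcal E=O(1).$$
Hence $\mathcal E=O(1)$, and the levels which are not good have measure $O(1)$.

\medskip\noindent\textbf{A long interval of degree zero.}
Let $\Omega\subset S^2/R$ be the complement of the images of $D^+$ and of the polar discs. It is connected. If $v_1<v_2$ are good, the restriction of $q$ to $C^0\cap\{v_1<u<v_2\}$ is proper over $\Omega$. No component is mapped to a single point of $\Omega$, since such a component would reach the level $v_1$.

The degree of $q$ over $\Omega$ is thus a non-negative integer, which vanishes only if $\Omega$ is not hit. It is additive over adjacent intervals and at most $\mathcal E/\mathrm{area}(\Omega)=O(1)$. Consequently there are good levels $v_1<v_2$ between which the degree is zero and for which $v_2-v_1\geq c_1\Lambda$, with $c_1>0$ independent of $\Lambda$.

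Between these levels, the part of $C^0$ over the polar discs already has degree $d$ over the base. The remaining part contains no whole sphere $\{u+i\theta=\mathrm{const}\}$, since it misses $q^{-1}(\Omega)$. By positivity of intersections, it is contained in $\{|\theta|\leq\eps\}$.

\medskip\noindent\textbf{Emptying the tube.}
Let $D^{++}$ be an open disc slightly larger than $D^+$. Let $C'$ be the part of $C$ in the subset $D^{++}\times(v_1+1,v_2-1)\times(-\frac18,\frac18)$ of $X_\Lambda$. By the previous paragraph, $C'$ lies in $D^+\times\R\times[-2\eps,2\eps]$, so $a$ is proper on $C'$. In this region $\omega$ has the periodic primitive $\lambda=\lambda_0-\theta\,da$, where $d\lambda_0=\sigma$.

Let $v_*$ be the midpoint of $[v_1,v_2]$, and let $\mathcal A(r)$ be the area of $C'\cap\{|a-v_*|\leq r\}$. Take a function $\chi(a)\geq0$ which equals $1$ for $|a-v_*|\leq r$, vanishes for $|a-v_*|\geq r+1$, and has $|\chi'|\leq2$. For $r<\frac12(v_2-v_1)-2$, Stokes' formula gives
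$$\mathcal A(r)\leq\int_{C'}\chi\,\omega=-\int_{C'}d\chi\wedge\lambda\leq c_2\big(\mathcal A(r+1)-\mathcal A(r)\big).$$
The constant $c_2$ does not depend on $r$ or $\Lambda$, because $J_1$ and $\lambda$ are periodic. Suppose $C'$ had a point with $a$ in the middle half of $[v_1,v_2]$. By Proposition \ref{prop facts}(4) and this inequality, its area would be exponentially large in $\Lambda$, contrary to \eqref{eq total}. So for large $\Lambda$ there is no such point.

Finally, choose a good level $-t$ in the middle third of $[v_1,v_2]$ with $E(-t)=O(1/\Lambda)$. Then (1) holds, and the slice has no arcs. Its $w$--length is $o(1)$. A loop of degree $j\leq d<p$ joins a point $w$ to $R^{-j}w$, so it lies at distance $o(1)$ from a pole. This proves (2).
\end{proof}

\subsection*{The area count}
Take $t$ as in Lemma \ref{lemma neck}. The level $\{h=-t\}$ cuts $C$ along the loops described there. Let $C_-$ and $B_-$ be the parts of $C$ and $B$ on the side of the cap.

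\begin{lemma}\label{lemma left}
For large $\Lambda$, we have $\omega(C_-)\geq d\,\omega(B_-)-1$.
\end{lemma}
\begin{proof}
The set $\{u=-t\}\setminus W$ is the complement of a ball in $S^2\times S^1$, so its first homology is detected by the $\theta$--degree. Its image under $f$ therefore contains a $2$--chain $G$ with $\partial G=\partial C_--d\,\partial B_-$. The cycle $Z=C_--dB_--G$ avoids $\{a\geq-1\}$. Hence $Z\cdot F=0$, and $[Z]=jF$ for some integer $j$.

We can close up the left half of $\Gamma$ by a disc in $\{a\geq-1\}$, which does not meet $Z$. It follows that $Z\cdot\Gamma=jp$, that is,
$$\omega(Z)=\tfrac1p\,Z\cdot\Gamma .$$
On $\{u=-t\}$, the symplectic form is the pull-back by $q$ of the area form of $S^2/R$, whose total area is $1/p$. The boundary of $q(f^{-1}G)$ has length $o(1)$ and lies at distance $o(1)$ from the poles. The degree of this chain at $[w_0]$ is $G\cdot\Gamma$. Thus $\omega(G)=\frac1pG\cdot\Gamma+o(1)$. Since $B_-\cdot\Gamma=1$, we obtain
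$$\omega(C_-)-d\,\omega(B_-)=\tfrac1p\,(C_-\cdot\Gamma-d)+o(1).$$
The curves $C_-$ and $\Gamma$ are $J$--holomorphic. They have no common component, as they are disjoint at the level $-t$. So $C_-\cdot\Gamma\geq0$, and we conclude because $d<p$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{theo base}]
Consider three parts of $C$ with disjoint interiors: $C_-$, the image of $C^0\cap\{u\geq-t\}$, and the part inside the balls. Lemmas \ref{lemma neck} and \ref{lemma left} and Proposition \ref{prop facts}(4) give
$$\omega(C)\geq d\,\omega(B_-)-1+dt+kc .$$
On the other hand, $\omega(B)=\omega(B_-)+t+\omega(\Delta_\np)$. By \eqref{eq total} and Lemma \ref{lemma action},
$$\omega(C)\leq d\,\omega(B_-)+dt+3d .$$
Hence $kc\leq3d+1\leq4\sqrt k$, which contradicts \eqref{eq packing}.
\end{proof}

\section{Non-simplicity}\label{section main}

We now prove Theorem \ref{theo main}. If $N_K$ were not meagre, a thin twist along $T$ would be a product of $C^0$--small maps, each of which can be cut off. Smoothing these maps creates an error which is $C^0$--small but otherwise unknown. We shall cancel the error near $F_0$ against the error near $F_1$, outside a thin tube, and then apply Theorem \ref{theo base}.

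\begin{lemma}\label{lemma baire}
Suppose $N_K$ is not meagre. Then there exist a compact neighbourhood $V$ of $K$ and $\gamma_1,\dots,\gamma_r\in\Ham(M,\omega)$ with the following property. For every $\delta>0$, consider the products $u_1\cdots u_r$, where $u_j\in\Hambar(M,\omega)$ is $\delta$--close to the identity and equals the identity on $\gamma_j(V)$. The closure of the set of these products is a neighbourhood of the identity.
\end{lemma}
\begin{proof}
For an open set $O$, let $G_O\subset\Hambar(M,\omega)$ be the closed subgroup of maps equal to the identity on $O$. Fix a countable basis of $M$. The group $N_K$ is generated by the $G_O$, where $O$ runs over the finite unions of basic sets which contain a Hamiltonian image of $K$. So one of countably many multiplication maps
$$\Phi:G_{O_1}\times\dots\times G_{O_r}\to\Hambar(M,\omega)$$
has non-meagre image. Its domain is second countable. Hence it contains a point $(x_1,\dots,x_r)$ all of whose neighbourhoods $\mathcal U$ have non-meagre image. For each such $\mathcal U$, the closure of $\Phi(\mathcal U)$ has an interior point. The closure of $\Phi(\mathcal U)\Phi(\mathcal U)^{-1}$ is then a neighbourhood of the identity.

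For $\alpha,\beta\in\mathcal U$, we have $\Phi(\alpha)\Phi(\beta)^{-1}=u_1\cdots u_r$, where
$$u_j=(\beta_1\cdots\beta_{j-1})\,\alpha_j\beta_j^{-1}\,(\beta_1\cdots\beta_{j-1})^{-1}.$$
This map is the identity on $\beta_1\cdots\beta_{j-1}(O_j)$, and it is $\delta$--close to the identity when $\mathcal U$ is small. Approximating $x_1\cdots x_{j-1}$ by a Hamiltonian diffeomorphism, we find $\gamma_j$ and $V$ with $\gamma_j(V)\subset x_1\cdots x_{j-1}(O_j)$ for all $j$. For small $\mathcal U$, these inclusions persist with $\beta$ in place of $x$.
\end{proof}

Let $g:Z\to M$ be a symplectic immersion of a compact four-manifold, possibly with corners. Suppose $u\in\Ham(M,\omega)$ is close enough to the identity on $g(Z)$. Then, on any given compact subset of the interior of $Z$, there is a unique map $g^*u$ close to the inclusion such that $g\circ g^*u=u\circ g$. It is a symplectic embedding, and $g^*$ respects products and inverses. We call a smooth path $g_t$ of such immersions \emph{exact} if $\partial_tg_t=dg_t(X_{P_t})$ for some functions $P_t$ on $Z$.

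The next lemma is the form in which we use the commutator trick of \cite{BS, HLS}.

\begin{lemma}\label{lemma commutator}
Let $g_t:Z\to M$, $t\in[0,1]$, be an exact path. Let $L\subset O$ be subsets of the interior of $Z$, with $L$ compact and $O$ open. If $u\in\Ham(M,\omega)$ is close enough to the identity on $\bigcup_tg_t(Z)$, there is a symplectomorphism $\kappa$ of $Z$, supported in $O$, such that
$$(g_0^*u)\circ\kappa=g_1^*u\quad\text{on }L .$$
Moreover, $\kappa$ tends uniformly to the identity when $u$ does so on $\bigcup_tg_t(Z)$.
\end{lemma}
\begin{proof}
Multiply $P_t$ by a function supported in $O$ and equal to $1$ near $L$, and integrate over short time intervals. This gives a subdivision $0=t_0<\dots<t_n=1$ and Hamiltonian diffeomorphisms $\chi_i$ of $Z$, supported in $O$, such that $g_{t_{i+1}}=g_{t_i}\circ\chi_i$ on a fixed neighbourhood of $L$. These data do not depend on $u$.

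Write $y_i=g_{t_i}^*u$. The commutator $\kappa_i=y_i^{-1}\chi_i^{-1}y_i\chi_i$ is compactly supported in $O$, so it extends to $Z$. It tends to the identity with $u$, because $\chi_i$ is fixed. On a smaller fixed neighbourhood of $L$ we have $y_{i+1}=\chi_i^{-1}y_i\chi_i=y_i\kappa_i$. We may thus take $\kappa=\kappa_0\cdots\kappa_{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo main}]
Suppose that $N_K$ is not meagre, and let $V$ and $\gamma_j$ be given by Lemma \ref{lemma baire}. Rescale $\omega$ so that $F_0$ and $F_1$ have area $1$.

\medskip\noindent\textbf{The twists.}
By the symplectic neighbourhood theorem, the two spheres extend to symplectic immersions $\iota_0,\iota_1:S^2\times Q\to V$, where $Q\subset\R^2$ is a small closed disc about $0$. Near their intersection point, $F_0$ and $T$ are the axes of a Darboux chart. We apply the neighbourhood theorem to both surfaces relative to this chart. After shrinking $Q$, we then have
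$$\iota_0^{-1}(T)=\{\so\}\times Q,\qquad\iota_1^{-1}(T)=\emptyset .$$
We also get a function $\mu\geq0$ near $T$, vanishing exactly on $T$ and generating a circle action. Near $\{\so\}\times Q$ it satisfies $\mu\circ\iota_0=x(z)$, the area of the round disc about $\so$ with $z$ on its boundary.

Let $\varphi\geq0$ be a function supported in a short interval $(0,\varrho)$, with $\int\varphi=40$. Put $H=\varphi\circ x$, $\tau=\phi_H^1$, and let $\psi\in\Ham(M,\omega)$ be the time-one map of $\varphi\circ\mu$. For small $\varrho$,
\begin{equation}\label{eq twist}
\int H\sigma=40,\qquad\iota_0^*\psi=\tau\times\Id,\qquad\iota_1^*\psi=\Id .
\end{equation}
Since $\psi$ preserves each orbit of the circle action, it tends uniformly to the identity as $\varrho\to0$.

\medskip\noindent\textbf{Joining the two immersions.}
As $K$ is path connected, there is a Hamiltonian isotopy $\xi_t$ which moves $\iota_0(\so,0)$ inside the interior of $V$ and satisfies $\xi_1\iota_0=\iota_1$ near $(\so,0)$. Shrink $Q$, and choose a small disc $Q'\subset S^2$ about $\so$, so that this equality holds on $Q'\times Q$ and $\xi_t\iota_0(Q'\times Q)\subset V$ for all $t$.

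We claim that for \emph{every} closed round disc $P\subset S^2$, the restrictions of $\iota_0$ and $\iota_1$ to $P\times Q$ are joined by an exact path of immersions into $V$. First move $P$ off the two poles by a Hamiltonian isotopy. Then lift it to the universal cover $(0,1)\times\R$ of their complement, with coordinates $(x,y)$. Apply the maps $(x,y)\mapsto(e^{-t}x,e^ty)$ and project back. This gives a path $j_t:P\to S^2$ of area-preserving immersions, from the inclusion to an immersion into $Q'$. Now concatenate
$$\iota_0\circ(j_t\times\Id),\qquad\xi_t\circ\iota_0\circ(j_1\times\Id),\qquad\iota_1\circ(j_{1-t}\times\Id).$$
The resulting path is exact because $P\times Q$ is simply connected.

\medskip\noindent\textbf{Cutting off the factors.}
Choose an annulus $A\subset Q$ symplectomorphic to $(\R/\ell\Z\times[-1,2],da\wedge d\theta)$, and restrict $\iota_0$, $\iota_1$ to $S^2\times A$. Let $u_1,\dots,u_r\in\Ham(M,\omega)$ be $2\delta$--close to the identity, and put
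$$v=\prod_{j=1}^r\gamma_j^{-1}u_j\gamma_j,\qquad\phi=u_1\cdots u_r\,v^{-1}.$$
For $i=0,1$, a Hamiltonian isotopy from $\Id$ to $\gamma_j$ gives an exact path from $\iota_i$ to $\gamma_j\iota_i$. For small $\delta$, Lemma \ref{lemma commutator} provides maps $\kappa_{ij}$, supported in $\{\theta<\frac12\}$, such that
$$(\iota_i^*u_j)\circ\kappa_{ij}=\iota_i^*(\gamma_j^{-1}u_j\gamma_j)\quad\text{for }-0.9\leq\theta\leq0.4 .$$
For $-\frac12\leq\theta\leq\frac32$, define
$$\Xi_i=\Big(\prod_{j=1}^r(\iota_i^*u_j)\circ\kappa_{ij}\Big)\circ\iota_i^*(v^{-1}).$$
We fix $\delta$ so small that, for all such $u_j$, the map $\Xi_i$ moves points by less than $\frac16\min(\eta,\ell)$ and
\begin{equation}\label{eq macro}
\Xi_i=\Id\ \text{ for }\theta\leq0.3,\qquad\Xi_i=\iota_i^*\phi\ \text{ for }\theta\geq0.6 .
\end{equation}

Next, we fix $\varrho$ so small that $H$ is as in Theorem \ref{theo base}, and that $\psi$ belongs to the neighbourhood given by Lemma \ref{lemma baire} for this $\delta$. Let $D$ and $\eps$ be given by Theorem \ref{theo base}.

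By Lemma \ref{lemma baire}, $\psi$ is a limit of products $u_1\cdots u_r$ of $\delta$--small Hamiltonian homeomorphisms for which $v$ is the identity on $V$. Replace each factor by a close enough Hamiltonian diffeomorphism. We obtain smooth maps $u_j$ as above, for which the error
$$g=\psi^{-1}\phi$$
is as close to the identity on $V$ as we wish. All the earlier choices remain fixed.

\medskip\noindent\textbf{Cancelling the error.}
Let $P$ be the complement of the open disc concentric to $D$ of one quarter its radius. Apply Lemma \ref{lemma commutator} to $g$ and to the path joining $\iota_0$ to $\iota_1$ on $P\times A$. We get a map $\kappa$, supported in the interior of $P\times A$ and in $\{\theta>\frac12\}$, such that $(\iota_0^*g)\circ\kappa=\iota_1^*g$ wherever $0.6\leq\theta\leq1.9$ and $z$ lies outside the disc concentric to $D$ of one third its radius. Extend $\kappa$ by the identity to $S^2\times A$, and set
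$$\Xi=\Xi_0\circ\kappa\circ\Xi_1^{-1}\quad\text{for }0\leq\theta\leq1 .$$
By \eqref{eq macro}, $\Xi=\Id$ for $\theta\leq\frac14$. By \eqref{eq twist} and \eqref{eq macro}, for $\theta\geq\frac34$ we have
$$\Xi=(\tau\times\Id)\circ e,\qquad e=(\iota_0^*g)\circ\kappa\circ(\iota_1^*g)^{-1}.$$
If $g$ is close enough to the identity on $V$, then $\kappa$ moves points by less than $\frac16\min(\eta,\ell)$ and $e$ moves them by less than $\eps$. Also, $e$ is then the identity for $z$ outside the disc concentric to $D$ of half the radius. In particular, it commutes with $\tau\times\Id$.

The lift of $\Xi$ to $S^2\times\R\times[0,1]$ is therefore a $(D,\eps)$--cut-off of $\phi_H^1$. Since $\int H\sigma=40$, this contradicts Theorem \ref{theo base}. Hence $N_K$ is meagre. By Baire's theorem it is a proper subgroup, and we have seen that it is normal and non-trivial.
\end{proof}

\section{Products of spheres and blow-ups}\label{section applications}

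\begin{proof}[Proof of Theorem \ref{theo examples}]
In $S^2\times S^2$, apply Theorem \ref{theo main} to
$$F_0=S^2\times\{\np\},\qquad F_1=\{\np\}\times S^2,\qquad T=\{\so\}\times S^2 .$$

Now let $(M_0,\omega_0)$ be any closed connected symplectic four-manifold. Donaldson's theorem \cite{donaldson}, applied to a nearby rational form, gives a closed embedded surface $T_0$ which is approximately holomorphic, hence $\omega_0$--symplectic. Blow up two small disjoint balls of equal capacity, the first meeting $T_0$ in a coordinate disc and the second disjoint from $T_0$. Let $E_1,E_2\subset M$ be the exceptional spheres and $T$ the proper transform of $T_0$. Then $T$ meets $E_1$ once, orthogonally, and misses $E_2$.

We use Gromov's $h$--principle for isosymplectic immersions of positive codimension \cite[\S3.4.2]{PDR}, \cite{EM}. It applies to a map from a compact symplectic surface to a symplectic four-manifold which preserves the total area, is an isosymplectic immersion near the boundary, and is covered by a symplectic bundle monomorphism extending its differential there. Such a map is homotopic, relative to a neighbourhood of the boundary, to an isosymplectic immersion. The monomorphism always exists, since $\mathrm{Sp}(4,\R)/\mathrm{Sp}(2,\R)\simeq S^3$ is $2$--connected.

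We take $M\setminus T$ as the target. A double cover of $E_2$ gives an immersed symplectic sphere $F_1\subset M\setminus T$ of class $2E_2$. Next, remove from $E_1$ a small disc about $E_1\cap T$, and join the remaining disc to $E_2$ by a tube in $M\setminus T$. Apply the $h$--principle and put the small disc back. This gives an immersed symplectic sphere $F_0$ of class $E_1+E_2$ which meets $T$ once, orthogonally. The two spheres have the same area. Both have Chern number $2$, so their normal bundles are trivial, and Theorem \ref{theo main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corol fragmentation}]
Normalize the two areas to be $1$, and let $K=F_0\cup F_1$ be the union of the two factors chosen above. A closed symplectic ball in $S^2\times S^2$ has capacity less than $1$ \cite{gromov}. The complement of $K$ is a product of two discs of area $1$, so it contains a ball of the same capacity. The two balls are Hamiltonian isotopic \cite[Corollary 1.5]{mcduff98}. Thus every Hamiltonian homeomorphism supported in a ball belongs to the group $N_K$, which is meagre.
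\end{proof}

\end{document}
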